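\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}{Definition}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\opt}{\mathrm{Opt}}
\newcommand{\rev}{\mathrm{Rev}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\disj}{\ensuremath{\mathsf{Disjointness}}}

\title{Approximately Optimal Auctions for Gross Substitutes\\ Require Exponential Communication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
When the bidders in a combinatorial auction have gross substitutes valuations, welfare can be maximized exactly with polynomial communication. We prove that \emph{revenue cannot be approximated within any constant factor}. Specifically, there is a commonly known distribution over scaled matroid rank functions on $m\ge\poly(k)$ items such that, with $k$ i.i.d.\ bidders, every Bayesian Incentive Compatible auction that communicates $2^{o(m/k^4)}$ bits earns an $O(1/\sqrt{\log k})$ fraction of the optimal revenue. The bound applies to the task of finding the allocation, even if the bidders cooperate in doing so.

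The bound is tight. The best approximation ratio for revenue under polynomial communication is $\Theta(\sqrt{\log k})$ for gross substitutes, submodular and XOS bidders, and $\Theta(\log k)$ for subadditive bidders.

The separation already appears with two bidders, for whom beating $9/10$ of the optimal revenue takes $2^{\Omega(m)}$ bits. If the priors are private, this holds on one fixed and easily described valuation profile, and the communication needed is linear in the length of the priors. So approximately optimal auctions are not, in general, locally implementable in the sense of Weinberg and Zhou.
\end{abstract}

\section{Introduction}\label{sec:intro}

A seller with $m$ items faces $k$ bidders, whose valuations for bundles are drawn independently from distributions $D_1,\ldots,D_k$. She would like to run a truthful auction (Bayesian Incentive Compatible, or BIC; see Section~\ref{sec:prelim}) whose expected revenue is close to optimal. A valuation can take exponentially many bits to write down, so she cannot simply ask for it. How much communication does she need?

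For welfare, the corresponding question is well understood. Polynomial communication suffices to maximize welfare exactly for gross substitutes bidders~\cite{NS06}, and within a constant factor for XOS and subadditive bidders~\cite{DNS10,Fei09}. One might hope for the same with revenue, since revenue maximization reduces to welfare maximization for single-dimensional bidders~\cite{Mye81} and for additive bidders~\cite{CDW12}. For richer valuations there are computational obstacles to such a reduction~\cite{CDW13,CW20}. But these arise with a \emph{single} bidder, and a single bidder poses no communication problem: he can sample his own bundle and name it in $m$ bits.

Weinberg and Zhou~\cite{WZ22} found an obstacle that needs several bidders. In their model only bidder $i$ knows $D_i$, and an auction is \emph{locally implementable} if its outcome on a profile can be found from about as many bits as it takes to state that profile. They prove that \emph{exactly} optimal auctions are not locally implementable. Their proof rests on complementary slackness, and they ask whether approximately optimal auctions can be made local in general. We show that they cannot, and we determine how much revenue is lost to limited communication.\\

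\noindent\textbf{The Communication Cost of Revenue.} We charge only for finding the allocation.

\begin{definition}[Running an Auction]\label{def:run}
Bidder $i$ holds $v_i$, and the bidders communicate on a blackboard using public and private coins. A protocol \emph{runs} an auction if, on every profile, each bidder learns his bundle and the bundles are jointly distributed as the auction prescribes. With \emph{common priors}, the protocol may depend on $D_1,\ldots,D_k$. With \emph{private priors}, $D_i$ is part of bidder $i$'s input, and the protocol runs some auction for each choice of priors.
\end{definition}

A lower bound for common priors also holds for private priors. Our main result is of this stronger kind.

\begin{theorem}[Main Result]\label{thm:main}
There is a constant $c>0$ such that the following holds for all $k\ge2$ and $m\ge k^5/c$. There is a distribution $D$ over scaled matroid rank valuations on $m$ items such that, for $k$ bidders drawn i.i.d.\ from the common prior $D$, every BIC auction that can be run with expected communication at most $2^{cm/k^4}$ earns an $O(1/\sqrt{\log k})$ fraction of the optimal revenue.

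For a distribution over subadditive valuations, the same holds with $O(1/\log k)$. In both cases the bound holds even relative to the revenue of a deterministic dominant-strategy auction.
\end{theorem}

Scaled matroid rank functions are gross substitutes, so the loss is not inherited from welfare maximization. It is not inherited from the single-bidder problem either, where a posted menu is approximately optimal for $D$ (Proposition~\ref{prop:single}). Nor does it come from the solution concept, since the benchmark is dominant-strategy and the protocol need only be BIC.

The theorem also covers auction formats that are not truthful. In any Bayes--Nash equilibrium of a format in which bidders may opt out, the equilibrium strategies form a protocol that runs a BIC auction. Taking $k=\lfloor m^{1/6}\rfloor$ gives a ratio of $\Omega(\sqrt{\log m})$ against $2^{\Omega(m^{1/3})}$ bits.

\subsection{Extension: Two Bidders, and Locality}

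An exponential separation between revenue and welfare needs only two bidders.

\begin{theorem}\label{thm:two}
Fix $\varepsilon\in(0,1/10)$ and let $m$ be large. Consider two bidders with scaled matroid rank valuations, and BIC auctions that earn a $9/10+\varepsilon$ fraction of the optimal revenue.
\begin{enumerate}
\item[(a)] For each bidder there is a family of priors of support size two, each specified by $N=2^{\Omega(m)}$ bits, such that running such an auction with private priors takes $\Omega(N)$ bits. This holds on the single profile where both bidders have the valuation $S\mapsto\min\{|S|,s\}/s$, for a fixed $s$.
\item[(b)] There are common priors for which running such an auction takes $2^{\Omega(m)}$ bits in expectation.
\end{enumerate}
\end{theorem}

Part (a) is the analogue for approximate revenue of the theorem of~\cite{WZ22}. The profile is known in advance and occurs with probability $(1-\varepsilon)^2$. Yet serving it takes a constant fraction of the bits that describe the priors. Those bits describe a rare type which is absent from the profile. Our lower bounds use valuations with long descriptions in this way, and make no claim about priors in which every type is short.

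\subsection{Matching Upper Bounds}

Both rates in Theorem~\ref{thm:main} are the right ones.

\begin{theorem}\label{thm:upper}
Let $k\ge2$.
\begin{enumerate}
\item[(a)] For XOS bidders, a dominant-strategy auction earns an $\Omega(1/\sqrt{\log k})$ fraction of the optimal BIC revenue and can be run with $O(km)$ bits under common priors. Under private priors $\poly(k,m)+O(k\log b)$ bits suffice, if all nonzero values and probabilities lie in $[2^{-b},2^b]$.
\item[(b)] Take any class of valuations containing zero, and any $C$-bit protocol that $\alpha$-approximates welfare in expectation on every profile from the class. Under common priors, some BIC auction earns an $\Omega(1/(\alpha\log k))$ fraction of the optimal revenue and can be run with $C+O(km)$ bits.
\end{enumerate}
\end{theorem}

For subadditive valuations with $b$-bit integer values, Feige~\cite{Fei09} gives $\alpha=2$ with $C=\poly(k,m,b)$. The best ratios under polynomial communication, in the worst case over $m$, are therefore as follows.
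\begin{center}
\begin{tabular}{lcc}
\toprule
Valuations & Welfare (known) & Revenue (this paper)\\
\midrule
Matroid rank, gross substitutes & $1$ & $\Theta(\sqrt{\log k})$\\
Submodular, XOS & $\Theta(1)$ & $\Theta(\sqrt{\log k})$\\
Subadditive & $\Theta(1)$ & $\Theta(\log k)$\\
\bottomrule
\end{tabular}
\end{center}

\subsection{Brief Technical Overview}

To earn revenue from a type, the seller must find a bundle that this type likes \emph{and richer types do not}. The relevant quantity is thus a difference of two valuations. A matroid rank function cannot single out a sparse family of bundles as unusually good, but a difference of two such functions can. We use this to hide a set packing problem inside an instance whose welfare problem is easy. One copy of the packing problem costs the seller a constant factor. To do better we place $\log k$ copies on the steps of an equal-revenue ladder, where their contributions add up while the revenue available without solving them does not.

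\subsection{Related Work}

\noindent\textbf{Communication in Combinatorial Auctions.} Lower bounds for welfare begin with~\cite{Nis02,NS06}, and our families of random partitions follow~\cite{Nis02}. Other work studies the communication cost of dominant strategies for welfare~\cite{DRV22,Qiu26}. None of these bounds separates revenue from welfare.\\

\noindent\textbf{Communication and Revenue.} Besides~\cite{WZ22}, the closest work is that of Rubinstein and Zhao~\cite{RZ21}, following~\cite{BGN17}. They prove exponential lower bounds for one gross substitutes buyer when the protocol must \emph{itself} be incentive compatible, and note that the bounds disappear without this requirement. We drop the requirement, as~\cite{WZ22} do. This makes our lower bounds stronger, and by~\cite{RZ21} it is necessary for Theorem~\ref{thm:upper}. We know of no earlier lower bound for approximate revenue in this model, other than those inherited from welfare.\\

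\noindent\textbf{Reductions from Revenue to Welfare.} The idea that optimizing revenue requires optimizing differences of valuations is due to Cai, Daskalakis and Weinberg~\cite{CDW13}. Collina and Weinberg~\cite{CW20} applied it to matroids. Both papers prove computational hardness for one bidder. Our Lemma~\ref{lem:ladder} is an instance of the duality framework of~\cite{CDW16}. Logarithmic relations between welfare and item-pricing revenue appear in~\cite{BBM08,AS17}.\\

\noindent\textbf{Multi-to-Single-Bidder Reductions.} Alaei~\cite{Ala14} introduced the ex ante approach that we use for Theorem~\ref{thm:upper}(a), and~\cite{AFHH13} gives approximately optimal local auctions in restricted settings. Chawla et al.~\cite{CCD25} compare sequential item pricing with ex ante item pricing. They find a gap of $\Omega(\sqrt{\log m})$ for XOS bidders and a constant gap for gross substitutes. Their results concern item pricings rather than communication. Our upper bounds also use surrogate matching~\cite{HKM11,BeiH11,DW12,RW18} and a core--tail split~\cite{LY13}.\\

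\noindent\textbf{Matroids and Set Intersection.} Balcan and Harvey~\cite{BH11} constructed matroids whose rank can be raised or lowered independently on a large family of sets. We need only a small change in rank, which the split matroids of~\cite{BKSYY} provide. Lower bounds for set intersection under product distributions appear in~\cite{BFS86,BFM18}. We prove the multi-party form that we need directly.

\subsection{Summary and Roadmap}

Section~\ref{sec:prelim} gives the model and three tools, and Section~\ref{sec:overview} outlines the proof of Theorem~\ref{thm:main}. Section~\ref{sec:construction} builds the distribution and Section~\ref{sec:analysis} analyzes it. Section~\ref{sec:conclusion} concludes. Appendix~\ref{app:omitted} contains two deferred proofs, and Appendices~\ref{app:two} and~\ref{app:upper} prove Theorems~\ref{thm:two} and~\ref{thm:upper}.

\section{Preliminaries}\label{sec:prelim}

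\subsection{Combinatorial Auctions}

\noindent\textbf{Setup and Notation.} The set of items is $M$. A valuation, or \emph{type}, is a monotone function $t:2^M\to\mathbb{R}_{\ge0}$ with $t(\emptyset)=0$. For a lottery $y$ over bundles, $t(y)$ is its expected value. A valuation is XOS if it is a maximum of nonnegative additive functions, and subadditive if $t(S\cup S')\le t(S)+t(S')$. The classes of scaled matroid rank, gross substitutes, submodular, XOS and subadditive valuations form an increasing chain (see~\cite{LLN06}). All priors have finite support.\\

\noindent\textbf{Optimal Auctions.} An auction maps each profile to a distribution over disjoint bundles and payments. Let $y_{i,t}$ and $p_i(t)$ be bidder $i$'s lottery and expected payment when he reports $t$ and the others are truthful. The auction is \emph{BIC} if, for all $i$ and all $t,t'$ in the support of $D_i$,
\[
t(y_{i,t})-p_i(t)\ \ge\ \max\{0,\ t(y_{i,t'})-p_i(t')\}.
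\]
Thus BIC includes interim individual rationality. The auction is \emph{dominant-strategy} if the same holds for every fixed report of the others. We write $\opt$ for the largest expected revenue of a BIC auction, and we call a BIC auction for one bidder a \emph{mechanism}.

\subsection{A Revenue Bound for Ladders}

\begin{lemma}\label{lem:ladder}
Suppose that a bidder has \emph{level} $\ell\in[L]$ with probability $f_\ell>0$, and put $\lambda_\ell=\sum_{\ell'\ge\ell}f_{\ell'}$. At level $\ell$ his valuation is $u/\lambda_\ell$ for a random function $u:2^M\to[0,1]$. Suppose that $u\ge g$ whenever $\ell\ge2$, for a fixed function $g$. Then in any BIC auction, writing $S$ for his bundle, his expected payment is at most
\[
1+\sum_{\ell<L}\E[u(S)-g(S)\mid \text{level }\ell].
\]
\end{lemma}
\begin{proof}
Let $W_\ell$, $G_\ell$ and $U_\ell$ be the expectations of $u(S)$, of $g(S)$ and of his utility, given level $\ell$. His expected payment at that level is $W_\ell/\lambda_\ell-U_\ell$. A type at level $\ell+1$ can report a fresh sample from level $\ell$, so
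\[
U_{\ell+1}\ \ge\ G_\ell/\lambda_{\ell+1}-(W_\ell/\lambda_\ell-U_\ell).
\]
Since $U_1\ge0$,
\[
\sum_\ell f_\ell U_\ell=U_1+\sum_{\ell<L}\lambda_{\ell+1}(U_{\ell+1}-U_\ell)\ \ge\ \sum_{\ell<L}\Big(G_\ell-\frac{\lambda_{\ell+1}}{\lambda_\ell}W_\ell\Big).
\]
Subtract this from $\sum_\ell f_\ell W_\ell/\lambda_\ell$ and use $f_\ell+\lambda_{\ell+1}=\lambda_\ell$. The expected payment is at most $W_L+\sum_{\ell<L}(W_\ell-G_\ell)$, and $W_L\le1$.
\end{proof}

\subsection{Split Matroids}

Let $1\le d\le s/2$ be integers with $s\le m$, and put $\eta=d/s$. Let $\cA$ be a family of $s$-element subsets of $M$, any two of which share at most $s-2d$ items. For $\cB\subseteq\cA$ define
\[
\rho_\cB(S)=\frac1s\,\min\Big\{s,\ |S|,\ \min_{A\in\cB}\big(|S\setminus A|+s-d\big)\Big\}.
\]

\begin{theorem}[\cite{BKSYY}]\label{thm:split}
The function $s\rho_\cB$ is the rank function of a matroid. Its independent sets are the sets $I$ with $|I|\le s$ and $|I\cap A|\le s-d$ for all $A\in\cB$.
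\end{theorem}

This is their hypergraph representation of elementary split matroids, with rank $s$ and every hyperedge bound equal to $s-d$.

\begin{observation}\label{obs:split}
(i) For $A\in\cA$, we have $\rho_\cB(A)=1-\eta$ if $A\in\cB$, and $\rho_\cB(A)=1$ otherwise.
(ii) If $\cB'\subseteq\cB$, then $0\le\rho_{\cB'}(S)-\rho_\cB(S)\le\eta$. The difference is positive only if $|S\cap A|>s-d$ for some $A\in\cB\setminus\cB'$.
\end{observation}
\begin{proof}
Part (i) holds because $|A\setminus A'|\ge2d$ for distinct $A,A'\in\cA$. For (ii), each additional term $|S\setminus A|+s-d$ is at least $s-d$. It can lower the minimum only if it is less than $|S|$, that is, if $|S\cap A|>s-d$.
\end{proof}

\subsection{Disjointness and Shared Pairs}

In \disj, two players decide whether their subsets of $[N]$ intersect. This takes $\Omega(N)$ bits, even with error probability $1/3$~\cite{KS92,Raz92}. We use it for Theorem~\ref{thm:two}(a).

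With common priors the inputs are independent, and we need a different problem. Give $k\ge2$ players independent uniform strings $x_1,\ldots,x_k\in[Q]^B$. Say that player $i$ \emph{holds} the pair $(j,q)\in[B]\times[Q]$ if $x_i(j)=q$. When $B$ is large, many pairs are held by everyone. Still, it is hard to find a pair held by even two players.

\begin{lemma}\label{lem:pairs}
Let $Q\ge8$. Consider a randomized protocol with expected communication $C$, in whose last step each player may write down a pair that he holds. The probability that some written pair is held by two or more players is at most $8k^2C/Q$.
\end{lemma}

The proof is in Appendix~\ref{app:omitted}. Note that the bound does not depend on $B$.

\section{Proof Overview}\label{sec:overview}

Both parts of Theorem~\ref{thm:main} follow the same outline.
\begin{enumerate}
\item[(i)] Section~\ref{sec:construction} defines the prior. There are $L=\lfloor\log_2k\rfloor$ levels, and each level has its own pool of items with many public partitions. A bidder's string $x$ selects his \emph{favorite} partitions. He values their parts an $\eta$ fraction more than other parts.
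\item[(ii)] Section~\ref{sec:good} gives a good auction. The bidders of one level almost always share a favorite partition. The seller hands out its parts and charges for the extra $\eta$ fraction, which no other level is willing to pay for. This earns $\Omega(\eta L)$ per bidder.
\item[(iii)] Section~\ref{sec:bad} bounds every auction with low communication. By Lemma~\ref{lem:ladder}, revenue beyond $1$ per bidder comes only from giving bidders nearly all of a favorite part. By Lemma~\ref{lem:pairs}, these parts come from different partitions. Such parts overlap, so only an $O(\eta)$ fraction of each level can be served in this way. The revenue per bidder is $1+O(\eta^2L)$.
\item[(iv)] Taking $\eta\approx1/\sqrt L$ gives a ratio of $\Omega(\sqrt L)$. A subadditive bidder can insist on an entire part, and then we can take $\eta=1/2$ for a ratio of $\Omega(L)$.
\end{enumerate}

\section{Our Construction and its Properties}\label{sec:construction}

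Let $Q$ be an integer with $\log_2Q\ge c_0k$, for a large constant $c_0$, and let $B=Q^k$. Put $L=\lfloor\log_2k\rfloor$. In the matroid case let $\eta=1/(8\lceil\sqrt L\rceil)$, and in the subadditive case let $\eta=1/2$.\\

\noindent\textbf{The levels.} Let $f_\ell=2^{-\ell}$ for $\ell<L$ and $f_L=2^{-(L-1)}$. In the notation of Lemma~\ref{lem:ladder}, $1/\lambda_\ell=w_\ell:=2^{\ell-1}$. Let $n_\ell=\lceil4kf_\ell\rceil$. We will use
\begin{equation}\label{eq:params}
f_\ell w_\ell\ge\tfrac12,\qquad 8\le n_\ell\le5kf_\ell,\qquad \sum_\ell 1/f_\ell\le2k.
\end{equation}

\noindent\textbf{The items.} Level $\ell$ has a \emph{pool} of $n_\ell s$ items, and the pools are disjoint. Each pool has one partition for every pair $z\in[B]\times[Q]$, and one more called the \emph{null} partition. Each partition has $n_\ell$ \emph{parts} of size $s$.

\begin{lemma}\label{lem:partitions}
There is a multiple $s=O(k^3\log Q)$ of $1/\eta$ for which the partitions can be chosen as follows. For $h\in\{2,3\}$, any $h$ parts from $h$ different partitions of pool $\ell$ have between $0.9s/n_\ell^{h-1}$ and $1.1s/n_\ell^{h-1}$ items in common.
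\end{lemma}

The proof is a union bound (Appendix~\ref{app:omitted}). The pools contain at most $5ks=O(k^4\log Q)$ items. Given $m\ge k^5/c$ with $c$ small, we can therefore choose $Q$ with $\log Q=\Omega(m/k^4)$ and $\log_2Q\ge c_0k$. Any remaining items lie in no pool.

Let $\cA$ be the family of all parts. Two parts share at most $1.1s/8$ items, so in the matroid case Theorem~\ref{thm:split} applies with $d=\eta s$. The next lemma says that parts from different partitions also overlap too much to be packed well.

\begin{lemma}\label{lem:packing}
Let $\eta\le1/8$. Take $h$ parts from $h$ different partitions of pool $\ell$. If there are disjoint sets, one for each part, each containing more than $(1-\eta)s$ items of its part, then $h\le1+4\eta n_\ell$.
\end{lemma}
\begin{proof}
Write $n=n_\ell$, assume $h\ge1$, and keep $h'=\min\{h,n\}$ of the parts. By the Bonferroni inequalities, their union has size at most
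\[
h's-0.9\binom{h'}2\frac sn+1.1\binom{h'}3\frac s{n^2}\ \le\ h's-\Big(0.9-\frac{1.1}3\Big)\binom{h'}2\frac sn\ \le\ h's-\frac{h'(h'-1)s}{4n}.
\]
The union also has more than $(1-\eta)h's$ items. So $h'<1+4\eta n<n$, and hence $h'=h$.
\end{proof}

\noindent\textbf{The distribution.} A bidder draws a level $\ell$ with probability $f_\ell$ and, independently, a uniform string $x\in[Q]^B$. His \emph{favorite} parts are the parts of the partitions of pool $\ell$ indexed by the pairs he holds. Call this family $\mathcal F_{\ell,x}$. His valuation is $w_\ell u_{\ell,x}$, where $u_{\ell,x}$ and a baseline function $g$ are defined as follows.
\begin{itemize}
\item \emph{Matroid case.} Let $u_{\ell,x}=\rho_{\cA\setminus\mathcal F_{\ell,x}}$ and $g=\rho_\cA$.
\item \emph{Subadditive case.} Let $g(S)=1/2$ for $S\ne\emptyset$, and $g(\emptyset)=0$. Let $u_{\ell,x}(S)=1$ if $S$ contains a favorite part, and $u_{\ell,x}(S)=g(S)$ otherwise. This is subadditive because nonempty sets have values in $[1/2,1]$.
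\end{itemize}
Say that a bundle $S$ \emph{satisfies} the bidder if $u_{\ell,x}(S)>g(S)$. The following properties are immediate in the subadditive case, and follow from Observation~\ref{obs:split} in the matroid case.

\begin{observation}\label{obs:types}
\begin{enumerate}
\item[(i)] $u_{\ell,x}$ equals $1$ on favorite parts and $1-\eta$ on all other parts.
\item[(ii)] $g\le u_{\ell,x}\le g+\eta$.
\item[(iii)] A satisfying bundle contains more than $(1-\eta)s$ items of some favorite part. In the subadditive case it contains the whole part.
\end{enumerate}
\end{observation}

For a single bidder this prior is easy. The next proposition gives a $4$-approximation once $\eta L\ge1$.

\begin{proposition}\label{prop:single}
With one bidder, the menu that offers every part of pool $\ell$ at price $\eta w_\ell$, for each $\ell$, earns at least $\eta L/2$. No mechanism earns more than $1+\eta L$.
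\end{proposition}
\begin{proof}
A favorite part gives utility $(1-\eta)w_\ell$, and every other part gives less. So the revenue is $\sum_\ell f_\ell\eta w_\ell\ge\eta L/2$. The upper bound is Lemma~\ref{lem:ladder}.
\end{proof}

\section{Bounding the Revenue}\label{sec:analysis}

\subsection{A Good Auction}\label{sec:good}

\begin{definition}[Common-Partition Auction]
Bidder $i$ is \emph{served} if every level $\ell$ is reported fewer than $n_\ell$ times by bidders $1,\ldots,i-1$. Other bidders receive nothing and pay nothing. At most $n_\ell$ served bidders report level $\ell$, and they are treated as follows.
\begin{itemize}
\item If some pair is held by all of them, take the first such pair. Give them distinct parts of its partition of pool $\ell$, at price $\eta w_\ell$ each.
\item Otherwise, give them distinct parts of the null partition of pool $\ell$ for free.
\end{itemize}
\end{definition}

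\begin{proposition}\label{prop:good}
The Common-Partition Auction is deterministic and dominant-strategy, and it earns at least $k\eta L/4$.
\end{proposition}
\begin{proof}
Whether a bidder is served does not depend on his own report. Consider a served bidder of level $\ell$. If he is truthful, his utility is $(1-\eta)w_\ell$ in both cases, by Observation~\ref{obs:types}(i). Under any report he receives one part. If it is a favorite, it comes from a non-null partition of pool $\ell$ and costs $\eta w_\ell$. If it is not, it is worth $(1-\eta)w_\ell$ and has a nonnegative price. So no report does better.

For the revenue, Chebyshev's inequality shows that the bidders before $i$ report level $\ell$ at least $n_\ell$ times with probability at most $1/(9kf_\ell)$. By~\eqref{eq:params}, bidder $i$ is served with probability at least $7/9$, whatever his own type. Now condition on all the levels, which determine who is served. A group of at most $k$ bidders agrees in each coordinate independently with probability at least $Q^{-(k-1)}$. So it holds a common pair with probability at least $1-e^{-Q}$. Hence a bidder of level $\ell$ pays $\eta w_\ell$ with probability at least $1/2$, and the revenue is at least $k\sum_\ell f_\ell\eta w_\ell/2\ge k\eta L/4$.
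\end{proof}

\subsection{Auctions with Low Communication}\label{sec:bad}

\begin{proposition}\label{prop:bad}
A BIC auction that can be run with expected communication at most $Q/(16k^3)$ earns at most $2k$ in the matroid case, and at most $3k$ in the subadditive case.
\end{proposition}
\begin{proof}
Let $H_\ell$ be the number of satisfied bidders of level $\ell$. Apply Lemma~\ref{lem:ladder} to each bidder, and use Observation~\ref{obs:types}(ii). The revenue is at most
\begin{equation}\label{eq:rev}
k+\eta\sum_{\ell<L}\sum_i\Pr[i\text{ is satisfied}\mid i\text{ has level }\ell]\ =\ k+\eta\sum_{\ell<L}\frac{\E[H_\ell]}{f_\ell}.
\end{equation}

Extend the protocol by one step. Each satisfied bidder chooses a favorite part as in Observation~\ref{obs:types}(iii), and writes down the pair that indexes its partition. He holds this pair. The step costs $O(k\log(BQ))=O(k^2\log Q)$ bits, which is at most $Q/(16k^3)$ when $c_0$ is large.

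The levels are independent of the strings, so we may regard them as coins of the protocol and apply Lemma~\ref{lem:pairs}. Except with probability $1/k$, no written pair is held by two bidders, and in particular the written pairs are distinct. The exceptional event contributes at most $1$ to $\E[H_\ell]$. Outside it, the satisfied bidders of level $\ell$ have chosen parts from different partitions of pool $\ell$, and their bundles are disjoint.

In the matroid case, Lemma~\ref{lem:packing} gives $\E[H_\ell]\le2+4\eta n_\ell\le2+20\eta kf_\ell$. By~\eqref{eq:params} and~\eqref{eq:rev}, the revenue is at most
\[
k+4\eta k+20\eta^2Lk\ \le\ k\big(1+\tfrac12+\tfrac{20}{64}\big)\ \le\ 2k.
\]

In the subadditive case, a satisfied bidder receives his whole part, and any two parts from different partitions of one pool intersect. So $\E[H_\ell]\le2$, and the revenue is at most $k+4\eta k=3k$.
\end{proof}

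\begin{proof}[Proof of Theorem~\ref{thm:main}]
By our choice of $Q$, we have $Q/(16k^3)\ge\sqrt Q\ge2^{cm/k^4}$ for a small constant $c$. By Proposition~\ref{prop:good}, a deterministic dominant-strategy auction earns at least $k\sqrt L/64$ in the matroid case and $kL/8$ in the subadditive case. Proposition~\ref{prop:bad} shows that a BIC auction within the communication bound earns at most a $128/\sqrt L$ or $24/L$ fraction of this, respectively.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

Under polynomial communication, revenue is harder to approximate than welfare. The additional loss is $\Theta(\sqrt{\log k})$ from matroid rank valuations up to XOS and $\Theta(\log k)$ for subadditive valuations. With common priors it is $O(\log k)$ for every class. This loss arises only when several bidders must be coordinated. We leave two questions.
\begin{itemize}
\item What is the best ratio for two gross substitutes bidders? Selling only to the more profitable bidder gives $1/2$, and Theorem~\ref{thm:two} rules out any constant above $9/10$.
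\item Does Theorem~\ref{thm:upper}(b) extend to private priors? Our proof asks each bidder to compute his interim lotteries, and these depend on the other bidders' priors.
\end{itemize}

\appendix

\section{Omitted Proofs from Sections~\ref{sec:prelim} and~\ref{sec:construction}}\label{app:omitted}

\begin{proof}[Proof of Lemma~\ref{lem:pairs}]
The bound is linear in $C$, so we may fix all coins and assume that the protocol is deterministic. Let $\Pi$ be its transcript. Given any prefix of $\Pi$, the strings $x_i$ remain independent, and the next bit changes only the conditional law of the speaker's string.

For a pair $z$, let $Z_{i,z}(t)$ be the probability that player $i$ holds $z$, given the first $t$ bits. This is a martingale in $t$ that starts at $1/Q$. Let $Z_{i,z}^*$ be its final value. Put $\theta=e^2/Q<1$. Let $\sigma_z$ be the first time at which $Z_{i,z}\ge\theta$ for some $i$, or the end of the protocol if there is no such time. In the first case exactly one player $i$ has $Z_{i,z}(\sigma_z)\ge\theta$, and we say that $i$ \emph{exposes} $z$. Every written pair is exposed by someone, since its writer has $Z^*_{i,z}=1$.

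Condition on a prefix at which $i$ exposes $z$. Every other player holds $z$ with probability less than $\theta$. By independence, any two given players both hold $z$ with probability at most $\theta Z_{i,z}(\sigma_z)$. The probability in the lemma is therefore at most
\begin{equation}\label{eq:expose}
k^2\theta\sum_{i,z}\E\big[Z_{i,z}(\sigma_z)\,\one\{i\text{ exposes }z\}\big].
\end{equation}

The function $\psi(y)=y\ln(Qy)-y+1/Q$ is convex and nonnegative on $[0,1]$, and $\psi(y)\ge y$ for $y\ge\theta$. By optional stopping and Jensen's inequality, each term of the sum in~\eqref{eq:expose} is at most
\[
\E\,\psi(Z_{i,z}(\sigma_z))\ \le\ \E\,\psi(Z^*_{i,z}).
\]
For fixed $i$ and $j$, the sum $\sum_q\psi(Z^*_{i,(j,q)})$ is the relative entropy of the law of $x_i(j)$ given $\Pi$, with respect to the uniform law. Its expectation is the mutual information $I(x_i(j);\Pi)$. The coordinates $x_i(j)$ are all independent, so
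\[
\sum_{i,j}I(x_i(j);\Pi)\ \le\ I(x_1,\ldots,x_k;\Pi)\ \le\ H(\Pi)\ \le\ C.
\]
The last step holds because the transcripts form a prefix-free set. Hence~\eqref{eq:expose} is at most $k^2\theta C\le8k^2C/Q$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:partitions}]
Arrange pool $\ell$ in $s$ columns of $n_\ell$ items. For each partition and each column, assign the items of the column to the $n_\ell$ parts by an independent uniform bijection. The intersection of $h$ parts from different partitions then has size $\mathrm{Bin}(s,n_\ell^{1-h})$. By the Chernoff bound, it is outside the stated range with probability at most $2\exp(-s/(300n_\ell^2))$. We have $n_\ell\le5k$, and there are at most $2L\,(5k(Q^{k+1}+1))^3=e^{O(k\log Q)}$ pairs and triples of parts to consider. So every $s$ above a large constant times $k^3\log Q$ works.
\end{proof}

\section{Two Bidders}\label{app:two}

We prove Theorem~\ref{thm:two}. Constants in this appendix may depend on $\varepsilon$.\\

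\noindent\textbf{The items.} Fix a rational $\eta\in[\frac14-\varepsilon,\frac14-\frac\varepsilon2]$, and let $s\le m/4$ be the largest integer for which $d=\eta s$ is an integer. Since $2\eta<1/2$, the Gilbert--Varshamov bound gives $N=2^{\Omega(m)}$ words $c_1,\ldots,c_N\in\{0,1\}^s$ at pairwise distance at least $2d$. Identify $2s$ of the items with $[s]\times\{0,1\}$, and put
\[
A^1_a=\{(h,c_a(h)):h\in[s]\},\qquad A^2_a=\{(h,1-c_a(h)):h\in[s]\}.
\]
Then $A^1_a$ and $A^2_a$ are disjoint. For $a\ne a'$ we have $|A^i_a\cap A^i_{a'}|\le s-2d$ and $|A^1_a\cap A^2_{a'}|\ge2d$. Let $E_1$ and $E_2$ be two further disjoint sets of $s$ items. For $X\subseteq[N]$, write $\rho^i_X$ for $\rho_\cB$ with $\cB=\{A^i_a:a\in X\}$.\\

\noindent\textbf{The distributions.} Bidder $i$ is \emph{low} with probability $1-\varepsilon$, and has valuation $u_i$. Otherwise he is \emph{high}, and has valuation $g_i/\varepsilon$.
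\begin{itemize}
\item In part (a), his prior is specified by a set $X_i\subseteq[N]$. We let $u_i=\rho^i_\emptyset$ and $g_i=\rho^i_{X_i}$. Note that $\rho^i_\emptyset(S)=\min\{|S|,s\}/s$.
\item In part (b), let $Q=\lfloor N^{1/3}\rfloor$ and $B=Q^2$, and regard $[B]\times[Q]$ as a subset of $[N]$. A low bidder draws a uniform $x_i\in[Q]^B$, and $X_i$ is the set of pairs he holds. We let $u_i=\rho^i_{[N]\setminus X_i}$ and $g_i=\rho^i_{[N]}$.
\end{itemize}
In both parts, $u_i(A^i_a)=1$ and $g_i(A^i_a)=1-\eta$ for $a\in X_i$, and $u_i(E_i)=g_i(E_i)=1$. Call a low bidder \emph{satisfied} by $S$ if $u_i(S)>g_i(S)$. By Observation~\ref{obs:split}, the difference is at most $\eta$, and a satisfied bidder has a \emph{witness} $a\in X_i$ with $|A^i_a\setminus S|<d$.

If both bidders are satisfied, their witnesses are equal. Otherwise the two sets would share at least $2d$ items, and one of the bidders would miss at least $d$ of them.\\

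\noindent\textbf{Good auctions.} In part (a), suppose that $a\in X_1\cap X_2$. Offer bidder $i$ the choice of $A^i_a$ at price $1$ or $E_i$ at price $1+\eta/\varepsilon$. The first is optimal for the low type. The second is optimal for the high type, who gets utility $(1-\eta)/\varepsilon-1\ge0$ from either. So $\opt\ge2(1+\eta)$.

In part (b), use the same prices. A high bidder receives $E_i$. A low bidder facing a high bidder receives $A^i_a$ for some $a\in X_i$. Two low bidders receive $A^1_a$ and $A^2_a$ for some $a\in X_1\cap X_2$, and receive and pay nothing if there is no such $a$. A low type has utility $0$ and cannot get more. A high type who reports low gets utility $(1-\eta)/\varepsilon-1$ or $0$. So this auction is dominant-strategy. The sets $X_1,X_2$ are disjoint with probability at most $e^{-Q}$, and hence $\opt\ge2(1+\eta)-2e^{-Q}$.\\

\noindent\textbf{The lower bounds.} Take a BIC auction, and let $\phi$ be the probability that both bidders are satisfied, given that both are low. Then
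\[
\sum_i\Pr[i\text{ is satisfied}\mid i\text{ is low}]\ \le\ 2\varepsilon+(1-\varepsilon)(1+\phi)\ \le\ 1+\varepsilon+\phi.
\]
By Lemma~\ref{lem:ladder} with $L=2$, the revenue is at most $2+\eta(1+\varepsilon+\phi)$. Suppose that the auction earns $(9/10+\varepsilon)\opt$, and in part (a) that $X_1\cap X_2\ne\emptyset$. For large $m$ we get
\[
\eta\phi\ \ge\ 0.8\eta-0.2+2\varepsilon-\eta\varepsilon-2e^{-Q}\ \ge\ 0.95\varepsilon-2e^{-Q}\ \ge\ \varepsilon/2,
\]
so $\phi\ge\varepsilon$.

In part (a), $\phi=0$ whenever $X_1\cap X_2=\emptyset$, since there is no common witness. The two bidders can thus solve \disj\ on $X_1,X_2$. They run the protocol $O(1/\varepsilon)$ times on the profile $(\rho^1_\emptyset,\rho^2_\emptyset)$, and after each run they announce whether they are satisfied. Hence the protocol uses $\Omega(N)$ bits on this profile.

In part (b), let the protocol have expected communication $C$. Given that both bidders are low, it uses at most $2C$ bits in expectation. Let each satisfied bidder then write down his witness. Lemma~\ref{lem:pairs} gives $\varepsilon\le\phi\le32(2C+O(\log Q))/Q$, so $C=\Omega(Q)=2^{\Omega(m)}$. \qed

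\section{Upper Bounds}\label{app:upper}

We prove Theorem~\ref{thm:upper}.

\subsection{Two Single-Bidder Lemmas}

Fix one bidder, and let $f(t)$ be the probability of type $t$. Let $\tau$ be the least nonnegative number with $\Pr[t(M)>\tau]\le1/k$, and let $K=\{t:t(M)\le\tau\}$ be the \emph{core}. Let $T$ be the largest revenue of a mechanism that allocates a nonempty bundle with probability at most $1/k$.

\begin{lemma}\label{lem:tail}
We have $\tau/k\le T$. Moreover, every mechanism $(y,p)$ has $\E[p(t)]\le2T+\E[\one_K\,p(t)]$.
\end{lemma}
\begin{proof}
Offer $M$ at price $\tau$. Since $\Pr[t(M)\ge\tau]\ge1/k$, we can break ties so that it sells with probability exactly $1/k$. This proves the first claim.

For the second, offer each lottery $y_t$ at price $\max\{p(t),\tau\}$, together with the option of buying nothing. Core types are content to buy nothing. A type with $p(t)>\tau$ keeps his option, because the other prices have only risen. So $\E[p(t)\one\{p(t)>\tau\}]\le T$. The remaining types outside $K$ pay at most $\tau$ under $p$, and contribute at most $\tau/k\le T$.
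\end{proof}

Given a lottery $z_t$ for each $t\in K$, a \emph{resale} is a mechanism that always sells either nothing or one of these lotteries, and sells option $t$ with total probability at most $f(t)$.

\begin{lemma}\label{lem:resale}
\begin{enumerate}
\item[(i)] Some resale earns at least $\big(\E[\one_K\,t(z_t)]-T\big)/(4\ln k)$.
\item[(ii)] Let $(y,p)$ be a mechanism with $t'(z_t)\le t'(y_t)$ for all $t\in K$ and all $t'$. Then some resale earns at least $\frac12\E[\one_K\,p(t)]-\E[\one_K\,(t(y_t)-t(z_t))]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a set $J\subseteq K$ of options and reserve prices $r_t\ge0$. Consider the linear program that maximizes $\sum_{t'}\sum_{t\in J}\xi(t',t)\,(t'(z_t)-r_t)$ over $\xi\ge0$, subject to $\sum_t\xi(t',t)\le f(t')$ and $\sum_{t'}\xi(t',t)\le f(t)$. Let $\xi$ be optimal, and let $\pi_t\ge0$ be optimal dual variables for the second family of constraints. Price option $t$ at $r_t+\pi_t$, and let type $t'$ buy it with probability $\xi(t',t)/f(t')$. By complementary slackness, every type makes only utility-maximizing choices, so this is a resale. Also, option $t$ sells with probability exactly $f(t)$ if $\pi_t>0$. Writing $\mu_t$ for the probability that option $t$ sells, the revenue is
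\[
P=\sum_{t\in J}\mu_tr_t+\sum_{t\in J}f(t)\pi_t .
\]

(i) For $\theta>0$, take $J=\{t\in K:t(z_t)\ge\theta\}$ and $r_t=\theta/2$. For each $t\in J$, either $\pi_t>0$ and option $t$ sells with probability $f(t)$, or type $t$ has positive utility and always buys. So a sale occurs with probability at least $\Pr[J]/2$, and $P\ge\theta\Pr[J]/4$. Let $P^*$ be the best revenue of a resale. Since $t(z_t)\le\tau$ on $K$,
\[
\E[\one_K\,t(z_t)]\ \le\ \frac\tau k+\int_{\tau/k}^{\tau}\frac{4P^*}\theta\,d\theta\ \le\ T+4P^*\ln k .
\]
(If $\tau=0$ the claim is trivial.)

(ii) Take $J=\{t\in K:p(t)\ge0\}$ and $r_t=p(t)/2$. Let $U(t)$ and $U'(t)$ be the utilities of type $t$ in $(y,p)$ and in the resale. A type $t\in J$ can buy his own option, so
\[
U'(t)-U(t)\ \ge\ p(t)/2-(t(y_t)-t(z_t))-\pi_t .
\]
On the other hand, if he buys option $t'$, then $U'(t)\le t(y_{t'})-p(t')/2\le U(t)+r_{t'}$. If he buys nothing, then $U'(t)=0\le U(t)$. Hence $\sum_{t\in J}f(t)(U'(t)-U(t))\le\sum_{t'\in J}\mu_{t'}r_{t'}$. Together these give
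\[
P\ \ge\ \sum_{t\in J}f(t)\big(p(t)/2-(t(y_t)-t(z_t))\big).
\]
Extending the sum to $K$ adds only negative terms.
\end{proof}

From now on, $K_i$ and $T_i$ denote these objects for bidder $i$. The \emph{tail auction} visits the bidders in order, runs for each one the mechanism that attains $T_i$, and stops after the first nonempty bundle. It is dominant-strategy, and it can be run with $km$ bits even under private priors. Each bidder is reached with probability at least $(1-1/k)^{k-1}\ge1/e$, so its revenue $P_{\mathrm{tail}}$ satisfies $\sum_iT_i\le eP_{\mathrm{tail}}$.

\subsection{XOS Bidders}

For $q\in\mathbb{R}^M_{\ge0}$ and $R\subseteq M$, let $\rev_i(q,R)$ be the largest revenue of a mechanism for $D_i$ that allocates only items of $R$, and allocates each item $j$ with probability at most $q_j$. Put $\rev_i(q)=\rev_i(q,M)$. This function is monotone, and it is concave because mechanisms can be mixed. We first find vectors $q_1,\ldots,q_k$ with
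\begin{equation}\label{eq:quotas}
\sum_iq_{ij}\le2\quad\text{for all }j,\qquad\qquad \sum_i\rev_i(q_i)\ge\opt/2 .
\end{equation}
Under common priors no communication is needed. Let $q^*_{ij}$ be the probability that an optimal auction gives item $j$ to bidder $i$. Its interim rules are mechanisms, so $q_i=q_i^*$ works.

Under private priors we use the following fact~\cite{NS06,BN09}. For any monotone valuations with integer values, an optimal solution of the configuration LP can be found with communication polynomial in the number of bidders, the number of items and the bit length of the values. (This LP gives each bidder a distribution over bundles, uses each item at most once in expectation, and maximizes expected welfare.)

Each bidder first announces the integer part of the base-two logarithm of his optimal single-bidder revenue, or that this revenue is zero, in $O(\log b)$ bits. If all are zero then $\opt=0$. Otherwise let $a$ be the largest announcement and put $\Delta=2^a/(2k)$, so that $k\Delta\le\opt/2$. Create $2k$ copies of each item. For a set $Y$ with $\nu_j(Y)$ copies of item $j$, let
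\[
V_i(Y)=\big\lfloor\rev_i(\nu(Y)/k)/\Delta\big\rfloor\ \le\ 4k .
\]
Giving bidder $i$ exactly $\lceil kq^*_{ij}\rceil$ copies of each item $j$ is feasible, and has welfare at least $\opt/\Delta-k$. Solve the configuration LP for $V_1,\ldots,V_k$, and let $q_i$ be the expectation of $\nu(Y)/k$ under bidder $i$'s distribution. By concavity, \eqref{eq:quotas} holds. This step does not use the realized valuations.

\begin{definition}[Sequential Auction with Rate $\gamma$]
Visit the bidders in order, and activate each one independently with probability $\gamma$. For an active bidder $i$, run the mechanism that attains $\rev_i(q_i,R_i)$, where $R_i$ is the set of unsold items.
\end{definition}

The set $R_i$ does not depend on bidder $i$'s report, so the auction is dominant-strategy. Bidder $i$ can sample his own bundle and announce it in $m$ bits. The revenue is $P_\gamma=\gamma\sum_iG_i(\gamma)$, where $G_i(\gamma)=\E[\rev_i(q_i,R_i)]$.

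\begin{proof}[Proof of Theorem~\ref{thm:upper}(a)]
Let $(y,p)$ attain $\rev_i(q_i)$, and put $W_i=\E[\one_{K_i}t(y_t)]$. For each value of $R_i$, let $z_t$ be the lottery $y_t$ with the items outside $R_i$ removed. Any resale of these lotteries is feasible for $\rev_i(q_i,R_i)$.

By~\eqref{eq:quotas}, each item is missing from $R_i$ with probability at most $2\gamma$. An XOS valuation $t$ dominates an additive function that agrees with it on a given bundle $S$, so $\E[t(S\cap R_i)]\ge(1-2\gamma)t(S)$. Averaging the two parts of Lemma~\ref{lem:resale} over $R_i$ gives
\[
G_i(1/4)\ \ge\ \frac{W_i/2-T_i}{4\ln k},\qquad\qquad G_i(\gamma)\ \ge\ \tfrac12\E[\one_{K_i}p(t)]-2\gamma W_i .
\]
Combining these with Lemma~\ref{lem:tail},
\[
\rev_i(q_i)\ \le\ 2T_i+2G_i(\gamma)+4\gamma W_i\ \le\ (2+8\gamma)T_i+2G_i(\gamma)+32\gamma\ln k\cdot G_i(1/4).
\]
Set $\gamma=1/(4\sqrt{\ln k})$ and sum over $i$. We obtain
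\[
\opt/2\ \le\ 5e\,P_{\mathrm{tail}}+8\sqrt{\ln k}\,P_\gamma+32\sqrt{\ln k}\,P_{1/4}.
\]
Choosing one of these three auctions uniformly at random proves the claim.
\end{proof}

\subsection{General Valuations}

\begin{proof}[Proof of Theorem~\ref{thm:upper}(b)]
For bidder $i$, let $\bar t=t$ if $t\in K_i$, and $\bar t=0$ otherwise. Let $W$ be the expected optimal welfare of the profile $(\bar t_1,\ldots,\bar t_k)$. In an optimal auction, individual rationality implies that core types pay at most $W$ in total. So Lemma~\ref{lem:tail} gives $\opt\le2\sum_iT_i+W$.

Run the welfare protocol on $(\bar t_1,\ldots,\bar t_k)$, and let $z_{i,t}$ be the law of bidder $i$'s bundle given $t_i=t$. Then $\sum_i\E[\one_{K_i}t(z_{i,t})]\ge W/\alpha$. For each bidder, take the resale of these lotteries given by Lemma~\ref{lem:resale}(i), and let $\mu_t\le f(t)$ be the probability that it sells option $t$.

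The \emph{surrogate auction} is as follows. If bidder $i$'s resale sells him option $t$, he pays its price and his surrogate is $t$. If it sells nothing, his surrogate is drawn with probability proportional to $f(t)-\mu_t$, where $\mu_t=0$ outside $K_i$. We run the welfare protocol on the profile of surrogates, with each surrogate $t$ replaced by $\bar t$. Bidders who bought an option keep their bundles, and the others receive nothing. This takes $C+k$ bits.

The surrogates are independent, and bidder $i$'s surrogate has law $D_i$. So a bidder who buys option $t$ receives exactly the lottery $z_{i,t}$. Each bidder therefore faces his resale, and the auction is BIC. Its revenue $P$ satisfies $W/\alpha\le4P\ln k+\sum_iT_i$. Hence
\[
\opt\ \le\ (2+\alpha)e\,P_{\mathrm{tail}}+4\alpha P\ln k,
\]
and the better of the two auctions proves the claim.
\end{proof}

\end{document}
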